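# Feedback Capacity Under Worst-Case Errors: Every Alphabet and Every Set of Error Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study block coding over a $q$-ary alphabet with noiseless feedback, when an adversary may corrupt a fraction $\tau$ of the symbols using errors from a prescribed set $\Gamma$. This is the Rényi–Ulam searching game with linearly many lies. We determine the largest zero-error rate $C_\Gamma(\tau)$ for all $q$, $\Gamma$ and $\tau$. The formula involves the value of a $q\times q$ matrix game and a threshold that equals $\frac13$, $\frac12$, $1$ or $\infty$. When all errors are allowed and $q\ge3$, it shows that the sphere-packing bound is achievable for every $\tau\le 1/q$. This completes, for every alphabet, the curve that Berlekamp and Zigangirov obtained for $q=2$. For the Z-channel, it shows that the rate achieved by Deppe, Lebedev, Maringer and Polyanskii is optimal. Both directions of the proof linearize a convex function at the current state, solve the resulting one-step problem, and chain the solutions into a path.

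## I. Introduction

How many messages can be sent without error in $n$ channel uses, if the sender sees every received symbol and an adversary may alter $t$ of them? Equivalently, how large a set can be searched with $n$ adaptive $q$-ary questions if $t$ answers may be lies? We answer this question to first order in the exponent, when $t$ is proportional to $n$ and the permitted errors are arbitrary but known.

Let $\mathcal X=\{0,\dots,q-1\}$ with $q\ge2$. Let $\Gamma$ be a set of pairs $(x,y)\in\mathcal X^2$ with $x\ne y$, the *permitted errors*. The cost of receiving $y$ when $x$ is sent is

$$
c(x,y)=\begin{cases}0,& y=x,\\ 1,&(x,y)\in\Gamma,\\ \infty,&\text{otherwise.}\end{cases}
$$

We say that $\Gamma$ is *complete* if it contains every pair with $x\ne y$. The Z-channel is the case $q=2$, $\Gamma=\{(1,0)\}$.

**Definition 1.** A *feedback code* of length $n$ and size $M$ is a family of maps $f_k:[M]\times\mathcal X^{k-1}\to\mathcal X$, $k\in[n]$. The *error count* of message $m$ on the output $y^k$ is

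$$
e_m(y^k)=\sum_{i=1}^k c\big(f_i(m,y^{i-1}),y_i\big).
$$

The code *corrects $t$ errors* if, for every $y^n$, at most one message has $e_m(y^n)\le t$. Let $M_\Gamma(n,t)$ be the largest size of such a code. The *capacity error function* is

$$
C_\Gamma(\tau)=\lim_{n\to\infty}\frac1n\log M_\Gamma(n,\lfloor\tau n\rfloor),\qquad \tau\ge0 .
$$

The existence of the limit is part of our result.

Our approach resembles the work of Asoodeh, Diaz, Alajaji and Linder [1] on privacy-constrained guessing. They write their objective in terms of maxima of linear forms, so that near a given filter only the active forms matter. They then join locally optimal directions into a path of optimal filters, and they certify optimality with a supporting line of the tradeoff curve.

A similar pattern appears for both players of the feedback game. The encoder controls a maximum of linear forms indexed by *pairs* of messages. The adversary, who acts as a privacy filter for the message, moves along the supporting lines of $C_\Gamma$.

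### A. Main Contributions

Theorem 1 gives $C_\Gamma(\tau)$ for every $q$, $\Gamma$ and $\tau$. It follows from a finite-length achievability bound (Theorem 2) and a matching converse (Theorem 3). We then evaluate the formula in three cases.

- For complete $\Gamma$ and $q\ge3$, Corollary 1 determines the whole curve. The new part is achievability throughout $0<\tau<1/q$.
- For the Z-channel, Corollary 2 determines the whole curve. The new part is the converse.
- For the $q$-ary generalized Z-channel, Corollary 3 replaces the known bounds with an exact expression.

### B. Related Work

Berlekamp [2] introduced the problem for the binary symmetric channel. He proved an upper bound consisting of the sphere-packing curve followed by a tangent line, and he achieved the linear part. After further constructions by Schalkwijk [3], Zigangirov [4] showed that the entire bound is tight. The searching formulation is surveyed in [5].

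For $q\ge3$ and complete $\Gamma$, the closest work is that of Ahlswede, Deppe and Lebedev [6]. They give the analogous upper bound. Their rubber method attains it for $\tau\ge1/q$ and at a sequence of isolated points below $1/q$. Lebedev [7] improved the lower bound between those points. To the best of our knowledge, the value of $C_\Gamma$ on the rest of $(0,1/q)$ has remained open.

The Z-channel corresponds to the half-lie game of Rivest et al. [8]. For a fixed number of lies, Dumitriu and Spencer [9] found the asymptotics of the game over an arbitrary channel. For linearly many lies, Deppe, Lebedev, Maringer and Polyanskii [10] achieved the rate in Corollary 2 and proved an upper bound that does not match it. Deppe, Lebedev and Maringer [11] gave bounds for generalized Z-channels. Without a limit on the number of errors, the problem becomes Shannon's zero-error feedback problem [12], and the matrix game below extends the one in his formula.

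Several of our tools are classical. Weighting messages by their error counts goes back to [2], [8], and dividing the weight in prescribed proportions goes back to Horstein [13]. Passing from a one-step inequality in every supporting direction to a long-run guarantee is Blackwell's approachability argument [14], which we implement with exponential weights [15]. The converse updates a Lagrange multiplier by online gradient steps [16] and ends with Berlekamp's two- and three-message arguments.

The new ingredients are Lemma 1, the potentials that couple a short list of messages to the remaining pool, and the adaptive converse.

### C. Notation

Logarithms are natural, $[n]=\{1,\dots,n\}$, and $h$ is the binary entropy function. For a probability vector $p$ on $\mathcal X$ and a matrix $K$, we write $pK(y)=\sum_xp(x)K(x,y)$. An output $y$ is *possible* for an input $x$ if $c(x,y)<\infty$.

### D. Organization

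Section II states the capacity formula, and Section III evaluates it for particular channels. Section IV describes the strategies of the two players. Section V concludes. All proofs are in the appendices.

## II. The Capacity Error Function

### A. A Matrix Game and a Threshold

For $\lambda\ge0$, put $\beta=e^{-\lambda}$. Let $K_\lambda(x,y)$ equal $1$, $\beta$ or $0$ according as $c(x,y)$ equals $0$, $1$ or $\infty$. Define

$$
\kappa(\lambda)=\min_p\max_y\,pK_\lambda(y),\qquad v(\lambda)=-\log\kappa(\lambda). \tag{1}
$$

The maximum in (1) is the probability of correctly guessing the output of the unnormalized channel $K_\lambda$.

Every $p$ has a coordinate of size at least $1/q$. Together with the choice of uniform $p$, this gives

$$
\frac1q\le\kappa(\lambda)\le\frac{1+(q-1)\beta}{q}. \tag{2}
$$

The upper bound is an equality for complete $\Gamma$, because it is then the average of $pK_\lambda(y)$ over $y$, whatever $p$ is.

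**Definition 2.** The *threshold* of $\Gamma$ is

$$
\tau_\Gamma=\begin{cases}
\infty,&\text{if some two inputs have no common possible output},\\
1,&\text{if every two inputs have one, but }\Gamma\text{ is not complete},\\
1/2,&\text{if }\Gamma\text{ is complete and }q\ge3,\\
1/3,&\text{if }\Gamma\text{ is complete and }q=2.
\end{cases}
$$

We set

$$
V(\lambda)=\min\{v(\lambda),\lambda\tau_\Gamma\},\qquad F(\tau)=\sup_{\lambda\ge0}\{V(\lambda)-\lambda\tau\}. \tag{3}
$$

When $\tau_\Gamma=\infty$, we read $\lambda\tau_\Gamma$ as $\infty$ for all $\lambda\ge0$. Thus $V$ is continuous on $[0,\infty)$, and $0\le V\le\log q$.

The following is our main result. Its proof is in Appendix F.

**Theorem 1.** *For every $q\ge2$, every $\Gamma$ and every $\tau\ge0$, the limit in Definition 1 exists and*

$$
C_\Gamma(\tau)=\sup_{\lambda\ge0}\Big\{\min\{v(\lambda),\lambda\tau_\Gamma\}-\lambda\tau\Big\}.
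$$

The two terms in the minimum describe two obstacles. Give each message the weight $\beta^{e_m}$. While many messages are plausible, the encoder can shrink their total weight at exponential rate $v(\lambda)$. When only a few remain, it can shrink the second largest weight at rate $\lambda\tau_\Gamma$. The theorem says that nothing more is lost when the adversary moves back and forth between these regimes.

### B. Geometric Properties

The next proposition, proved in Appendix A, explains the name of $\tau_\Gamma$.

**Proposition 1.** *The function $F$ is convex, nonincreasing, and continuous on $(0,\infty)$, with $F(0)=\log q$. Moreover, $F(\tau)>0$ if and only if $\tau<\tau_\Gamma$.*

## III. Particular Channels

The computations for this section are in Appendix B.

### A. Symmetric Errors

**Corollary 1.** *If $\Gamma$ is complete and $q\ge3$, then*

$$
C_\Gamma(\tau)=\begin{cases}
\log q-h(\tau)-\tau\log(q-1),&0\le\tau\le 1/q,\\
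(1-2\tau)\log(q-1),&1/q\le\tau\le1/2,\\
0,&\tau\ge1/2.
\end{cases}
$$

For $\tau\le1/q$, this is the Shannon capacity of the $q$-ary symmetric channel with error probability $\tau$. In that range, feedback makes worst-case errors no more costly than random errors. For $q=2$, Theorem 1 gives another proof of the Berlekamp–Zigangirov theorem.

### B. The Z-Channel

**Corollary 2.** *If $q=2$ and $\Gamma=\{(1,0)\}$, then*

$$
C_\Gamma(\tau)=(1+\tau)\log\frac{2}{1+\tau}+\tau\log\tau,\qquad 0\le\tau\le1 .
$$

The difficulty in the converse is that the adversary can spend an error only when a $1$ is sent. With feedback, the frequency of ones is not fixed in advance. A random filter with constant crossover probability may therefore overspend or underspend the budget. The adversary of Section IV-B adjusts its behavior as the transmission proceeds.

### C. Generalized Z-Channels

**Corollary 3.** *If $q\ge3$ and $\Gamma=\{(x,x-1):1\le x\le q-1\}$, then*

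$$
C_\Gamma(\tau)=\sup_{0<\beta\le1}\Big\{\log\sum_{i=0}^{q-1}(q-i)(-\beta)^i+\tau\log\beta\Big\}.
$$

## IV. Paths of Locally Optimal Strategies

### A. The Encoder

**Theorem 2.** *For every $\Gamma$ and $\lambda>0$, there are constants $c_0$ and $n_0$ with the following property. If $n\ge n_0$, $t\ge0$ and*

$$
\log M\le nV(\lambda)-\lambda t-c_0\sqrt{n\log n},
$$

*then some feedback code of length $n$ and size $M$ corrects $t$ errors.*

The proof is in Appendix D. The encoder keeps a *list* of polynomially many messages, which it treats individually. The other messages form a *pool*, whose weight is almost perfectly divisible.

Suppose that $\Gamma$ is complete, and let $\ell_i$ denote the log-weights. Decoding succeeds when the second largest $\ell_i$ is below $-\lambda t$. That quantity is at most

$$
\max_{i<j}\tfrac12(\ell_i+\ell_j), \tag{4}
$$

which is a maximum of linear forms. Every subgradient of (4) is a probability vector with entries at most $\frac12$. We represent the pool by many identical coordinates, so its total share of the subgradient may be arbitrarily close to one.

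The next lemma, proved in Appendix C, solves the one-step problem for every such subgradient.

**Lemma 1.** *Let $\Gamma$ be complete and $\lambda>0$. Let $\alpha_0>0$ and $\alpha_1,\dots,\alpha_l\in[0,\frac12]$ sum to one. There are symbols $x_1,\dots,x_l$ and a probability vector $p$ such that, for every $y\in\mathcal X$,*

$$
\alpha_0\log pK_\lambda(y)+\sum_{i=1}^l\alpha_i\log K_\lambda(x_i,y)\le-V(\lambda). \tag{5}
$$

The steps of the game are not infinitesimal, so we apply the lemma to a smoothed version of (4). When $\Gamma$ is not complete, a single output can eliminate messages, and a different potential takes advantage of this.

### B. The Adversary

**Theorem 3.** *For every $\Gamma$ and $0<\sigma<\tau$,*

$$
\limsup_{n\to\infty}\frac1n\log M_\Gamma(n,\lfloor\tau n\rfloor)\le F(\sigma).
$$

The proof is in Appendix E. The adversary works in blocks. In each block it selects a slope $\lambda$ and uses the line $V(\lambda)\le F(\sigma)+\lambda\sigma$. It raises $\lambda$ after spending too many errors and lowers it after spending too few. A block for which $\lambda\tau_\Gamma<v(\lambda)$ is postponed to a final contest among three messages. No concavity of $v$ is needed.

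## V. Conclusion

We determined the zero-error feedback capacity under a linear budget of worst-case errors, for every finite alphabet and every set of permitted errors. In particular, the upper bound of [6] for symmetric errors and the lower bound of [10] for the Z-channel are both tight.

Our results do not cover errors with unequal finite costs or decoding to a list of fixed size larger than one. We have not addressed encoding complexity or the optimal second-order term.

## Appendix A: Proof of Proposition 1

The function $F$ is a supremum of nonincreasing affine functions and takes values in $[0,\log q]$. It is therefore convex, nonincreasing, and continuous on $(0,\infty)$. By (2), $V(\lambda)\to\log q$ as $\lambda\to\infty$, so $F(0)=\log q$.

If $\tau\ge\tau_\Gamma$, then $V(\lambda)\le\lambda\tau$ for every $\lambda$, so $F(\tau)=0$. Now let $\tau<\tau_\Gamma$.

If $\tau_\Gamma=\infty$, take $p$ uniform on two inputs with no common possible output. This gives $F(\tau)\ge V(0)\ge\log2$.

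In the remaining cases it suffices to show that $V(\lambda)/\lambda\to\tau_\Gamma$ as $\lambda\downarrow0$. For complete $\Gamma$, this follows from $v(0)=0$ and $v'(0)=(q-1)/q\ge\tau_\Gamma$.

If $\tau_\Gamma=1$, choose $a,a'$ with $c(a,a')=\infty$, and put

$$
p(a)=\frac{1-\beta}{2-\beta},\qquad p(a')=\frac1{2-\beta}.
$$

Then $pK_\lambda(y)\le1/(2-\beta)$ for all $y$. Hence $v(\lambda)\ge\log(2-e^{-\lambda})=\lambda+O(\lambda^2)$. ∎

## Appendix B: Proofs of Corollaries 1–3

*Corollary 1.* Here $v(\lambda)=\log q-\log(1+(q-1)\beta)$, which is concave in $\lambda$. The inequality $v(\lambda)\le\lambda/2$ is equivalent to

$$
(1-\sqrt\beta)\big(1-(q-1)\sqrt\beta\big)\ge0 .
$$

Thus $V(\lambda)=\lambda/2$ up to $\lambda^*=2\log(q-1)$, and $V=v$ afterwards. Also,

$$
v'(\lambda)=\frac{(q-1)\beta}{1+(q-1)\beta},\qquad v'(\lambda^*)=\frac1q,
$$

so $V$ is concave. For $0<\tau\le1/q$, the supremum in (3) is attained at $\beta=\tau/((q-1)(1-\tau))$. For $1/q\le\tau\le1/2$, it is attained at $\lambda^*$. Substitution gives the formula, and Proposition 1 covers the remaining values of $\tau$.

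*Corollaries 2 and 3.* Consider $\Gamma=\{(x,x-1):1\le x\le q-1\}$ for any $q\ge2$. Put

$$
s_j=\frac{1-(-\beta)^j}{1+\beta}\ge0,\qquad S=\sum_{j=1}^qs_j=\sum_{i=0}^{q-1}(q-i)(-\beta)^i .
$$

Then $s_0=0$ and $s_{j+1}+\beta s_j=1$. The probability vector $p(x)=s_{q-x}/S$ has $pK_\lambda(y)=1/S$ for every $y$. The probability vector $r(y)=s_{y+1}/S$ has $\sum_yK_\lambda(x,y)r(y)=1/S$ for every $x$. Hence $\kappa(\lambda)=1/S$.

If $q\ge3$, the inputs $0$ and $2$ have no common possible output. So $\tau_\Gamma=\infty$, which proves Corollary 3.

If $q=2$, then $\tau_\Gamma=1$ and $v(\lambda)=\log(2-\beta)\le\lambda$. For $0<\tau\le1$, the function $\log(2-\beta)+\tau\log\beta$ is maximized at $\beta=2\tau/(1+\tau)$. This proves Corollary 2. ∎

## Appendix C: Proof of Lemma 1

Write $\kappa=(1+(q-1)\beta)/q$ and $\rho=e^{-V(\lambda)}=\max\{\kappa,\beta^{\tau_\Gamma}\}$.

We first choose the symbols. Start with the singletons $\{1\},\dots,\{l\}$, each of $\alpha$-mass at most $\frac12$. While at least four groups remain, merge the two lightest. Their combined mass is at most $\frac12$, so we end with at most three groups of mass at most $\frac12$.

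If $q=2$ and three groups remain, merge the two lightest once more. The resulting mass is at most $\frac23$. Now give different groups different symbols. With

$$
A_y=\sum_{i:\,x_i=y}\alpha_i,\qquad A=\sum_yA_y=1-\alpha_0,
$$

we have $A_y\le1-\tau_\Gamma$ for every $y$.

We next choose $p$. Put

$$
g_y=\big(\rho\,\beta^{A_y-A}\big)^{1/\alpha_0}.
$$

Since $\rho\ge\beta^{\tau_\Gamma}\ge\beta^{1-A_y}$, we have $g_y\ge\beta$.

The arithmetic–geometric mean inequality gives $\beta^{(q-1)/q}\le\kappa\le\rho$. A second application gives

$$
\frac1q\sum_yg_y\ge\big(\rho\,\beta^{-A(q-1)/q}\big)^{1/\alpha_0}\ge\big(\rho^{1-A}\big)^{1/\alpha_0}=\rho\ge\kappa .
$$

Consequently $\sum_y(g_y-\beta)\ge q(\kappa-\beta)=1-\beta>0$.

Let $p(y)$ be proportional to $g_y-\beta$. Then

$$
pK_\lambda(y)=\beta+(1-\beta)p(y)\le g_y .
$$

The left side of (5) is therefore at most $\alpha_0\log g_y+(A-A_y)\log\beta=\log\rho$. ∎

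## Appendix D: Proof of Theorem 2

Fix $\lambda>0$ and abbreviate $K=K_\lambda$, $\kappa=\kappa(\lambda)$ and $V=V(\lambda)$. Let

$$
\rho=e^{-V}=\max\{\kappa,\beta^{\tau_\Gamma}\}\in[1/q,1),\qquad s=\sqrt{\frac{\log n}{n}} .
$$

We take $n\geq2$ large enough that $sV\le\frac12$.

The current weight of message $m$ is $w_m=\beta^{e_m}$, with $\beta^\infty=0$. If $m$ sends $x$ and $y$ is received, its weight is multiplied by $K(x,y)$.

At each step we assign a symbol to every message, using only the past outputs. This defines a feedback code. It fails to correct $t$ errors only if, for some output sequence, two messages finish with weight at least $\beta^t$.

### The pool and the list

We maintain a partition of $[M]$ into a pool $\mathcal P$ and a list $\mathcal L$, and a number $R>0$ satisfying

$$
\sum_{m\in\mathcal P}w_m\le R. \tag{6}
$$

Initially $\mathcal P=[M]$ and $R=M$. Each step has three parts.

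1. *Promotion.* Move every pool message with $w_m>R/n$ to the list. By (6), fewer than $n$ messages move, and each has weight at most $R$.

2. *Assignment.* Choose symbols for the listed messages and a probability vector $p$, by the rules given below. Assign symbols to the pool so that the pool messages sending $x$ have total weight at most $(p(x)+1/n)R$.

3. *Update.* After $y$ is received, replace $R$ by $(pK(y)+q/n)R$.

The assignment of the pool is always possible. Fill the classes one at a time, closing class $x$ as soon as its weight is at least $p(x)R$. No class exceeds this target by more than $R/n$. If every class closes, (6) shows that any remaining messages have weight zero, and they may be placed anywhere.

The update preserves (6), since the new pool weight is at most $\sum_x(p(x)+1/n)K(x,y)R$. Messages never return to the pool, and the list never has more than $n^2$ members.

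### Case I: $\Gamma$ is complete

All weights are positive in this case. Create $N=n^2+2$ slots, and let each promoted message take a free slot permanently. At least two slots always remain free.

Define $u_i=w_m$ if slot $i$ holds message $m$, and $u_i=R$ if slot $i$ is free. Our potential is

$$
\Phi=\sum_{i<j}(u_iu_j)^s .
$$

Promotion replaces a value $R$ by a value at most $R$, so it does not increase $\Phi$.

After promotion, consider a random pair $\{I,J\}$ that equals $\{i,j\}$ with probability $(u_iu_j)^s/\Phi$. Set

$$
\alpha_i=\tfrac12\Pr\big(i\in\{I,J\}\big).
$$

These numbers sum to one, and none exceeds $\frac12$. Let $\alpha_0>0$ be their sum over the free slots. Apply Lemma 1 to $\alpha_0$ and the numbers $\alpha_i$ of the occupied slots. It supplies the symbols $x_i$ of the listed messages and the vector $p$.

Suppose that $y$ is received. Put $\Delta_i=\log K(x_i,y)$ for an occupied slot and $\Delta_i=\log pK(y)$ for a free slot. Then $\Delta_i\in[-\lambda,0]$. Because $pK(y)\ge\beta$, every new value satisfies

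$$
u_i'\le\Big(1+\frac{q}{\beta n}\Big)e^{\Delta_i}u_i .
$$

By (5),

$$
\mathbb E[\Delta_I+\Delta_J]=2\sum_{i=1}^N\alpha_i\Delta_i\le-2V .
$$

Hoeffding's lemma [17] states that a random variable $U$ with values in an interval of length $d$ satisfies $\mathbb Ee^{sU}\le\exp(s\,\mathbb EU+s^2d^2/8)$. Applying it with $d=2\lambda$ gives

$$
\frac{\Phi'}{\Phi}\le\Big(1+\frac q{\beta n}\Big)^{2s}\exp\Big(-2sV+\frac{s^2\lambda^2}{2}\Big).
$$

Initially $\Phi\le N^2M^{2s}$. After $n$ steps, for every output sequence,

$$
\frac{\log\Phi}{2s}\le\log M-nV+\frac{\log N}{s}+\frac{ns\lambda^2}{4}+\frac q\beta. \tag{7}
$$

Suppose that two messages finish with weight at least $\beta^t$. A listed message contributes its own slot. A pool message forces $R\ge\beta^t$ by (6), and two free slots are available. In all cases there are two distinct slots with values at least $\beta^t$, so $\Phi\ge\beta^{2st}$.

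Since $N\le n^3$, inequality (7) now gives

$$
\log M\ge nV-\lambda t-\Big(3+\frac{\lambda^2}4\Big)\sqrt{n\log n}-\frac q\beta .
$$

This contradicts the hypothesis of the theorem when $c_0$ is large enough.

### Case II: $\Gamma$ is not complete

There are inputs $a,a'$ such that, for every output $y$,

$$
c(a,y)=\infty\quad\text{or}\quad c(a',y)\ge\tau_\Gamma. \tag{8}
$$

If $\tau_\Gamma=\infty$, take two inputs with no common possible output. If $\tau_\Gamma=1$, take any pair with $c(a,a')=\infty$.

The pool always uses a minimizer $p$ in (1). Writing $R_k$ for the value of $R$ after $k$ outputs, and using $1/q\le\kappa\le\rho$, we have

$$
R_k\le M(\kappa+q/n)^k\le e^{q^2}M\rho^k,\qquad 0\le k\le n. \tag{9}
$$

For the list we use the potential

$$
\Psi=\sum_{m\in\mathcal L}w_m^s-\max_{m\in\mathcal L}w_m^s,
$$

with $\Psi=0$ when the list is empty. Observe that $\Psi$ is at most the sum obtained by omitting any one listed message. In particular, promotion increases $\Psi$ by at most $nR^s$.

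Put $\varepsilon=sV\in(0,\frac12]$, so that $\rho^s=e^{-\varepsilon}$. If $\Psi=0$ after promotion, it stays zero during that step under any assignment. Otherwise, let $m_1$ be a heaviest listed message. It sends $a$. The other listed messages are assigned as follows.

- If some listed $m_2\ne m_1$ has $w_{m_2}^s\ge\varepsilon\Psi$, all of them send $a'$.
- Otherwise, greedily choose $\mathcal A\subseteq\mathcal L\setminus\{m_1\}$ with $\varepsilon\Psi\le\sum_{m\in\mathcal A}w_m^s\le2\varepsilon\Psi$. The members of $\mathcal A$ send $a$, and the rest send $a'$.

Suppose first that the output $y$ has $c(a,y)=\infty$. Every message that sent $a$ then has weight zero, and no weight increases. Under the first rule, omit $m_2$ from the new sum. Under the second rule, the contribution of $\mathcal A$ has disappeared. Either way,

$$
\Psi'\le(1-\varepsilon)\Psi\le e^{-\varepsilon}\Psi .
$$

Suppose instead that $c(a,y)<\infty$. By (8), the weight of every message that sent $a'$ is multiplied by at most $\beta^{\tau_\Gamma}\le\rho$. Omitting $m_1$ from the new sum gives

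$$
\Psi'\le\big(2\varepsilon+(1-2\varepsilon)e^{-\varepsilon}\big)\Psi
=e^{-\varepsilon}\big(1+2\varepsilon(e^\varepsilon-1)\big)\Psi
\le e^{-\varepsilon+4\varepsilon^2}\Psi .
$$

Thus the values after successive outputs satisfy

$$
\Psi_{k+1}\le\rho^se^{4\varepsilon^2}\big(\Psi_k+nR_k^s\big),\qquad\Psi_0=0 .
$$

Together with (9), this yields

$$
\Psi_n\le n^2e^{4n\varepsilon^2}\big(e^{q^2}M\rho^n\big)^s. \tag{10}
$$

Suppose that two messages finish with weight at least $\beta^t$. If one is in the pool, then $R_n\ge\beta^t$. If both are listed, then $\Psi_n\ge\beta^{st}$. By (9) and (10), either alternative implies

$$
\log M\ge nV-\lambda t-(2+4V^2)\sqrt{n\log n}-q^2 .
$$

This again contradicts the hypothesis when $c_0$ is large enough. ∎

## Appendix E: Proof of Theorem 3

We need two lemmas. Both apply to an arbitrary feedback code, after an arbitrary sequence of past outputs.

**Lemma 2.** *Let $\mathcal S$ be a nonempty set of messages, $\lambda\ge0$ and $b\ge1$. There are $b$ further outputs, an integer $k\in\{0,\dots,b\}$ and a nonempty set $\mathcal S'\subseteq\mathcal S$ such that each member of $\mathcal S'$ incurs exactly $k$ further errors, and*

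$$
\log|\mathcal S'|\ge\log|\mathcal S|-b\,v(\lambda)+\lambda k-\log(b+1). \tag{11}
$$

*In particular, $\lambda k\le b(1+\log q)$.*

*Proof.* Give each member of $\mathcal S$ weight one, and update the weights with $K_\lambda$. At each step, let $p(x)$ be the fraction of the total weight carried by the messages that send $x$. By (1), some output multiplies the total weight by at least $\kappa(\lambda)$. Choose that output.

If $N_k$ messages incur exactly $k$ errors in these $b$ steps, then

$$
\sum_{k=0}^bN_ke^{-\lambda k}\ge|\mathcal S|\,\kappa(\lambda)^b .
$$

The largest term gives (11). The last assertion follows from $|\mathcal S'|\le|\mathcal S|$, $v(\lambda)\le\log q$ and $\log(b+1)\le b$. ∎

**Lemma 3.** *Suppose that $\tau_\Gamma<\infty$. Given three messages and an integer $r\ge0$, there are $r$ further outputs on which two of the messages each incur at most $\tau_\Gamma r+1$ further errors.*

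*Proof.* If $\tau_\Gamma=1$, fix two messages and always choose an output possible for both. If $\tau_\Gamma=\frac12$, fix two messages and output their symbols in turn.

If $\tau_\Gamma=\frac13$, put $L=\lceil r/3\rceil$ and count only the new errors. Output the majority symbol of the three messages for as long as each has at most $L$ errors. Every such step adds at most one error in total. If no count exceeds $L$, we are done.

Otherwise, one message reaches $L+1$ errors at some step $j$. The other two then have at most $L$ errors each, and at most $j-L-1$ together. From then on, output the symbol of whichever of these two has more errors, breaking ties arbitrarily. Their final total is at most $r-L-1\le2L-1$. One of them could pass $L$ only at a step when both already had $L$ errors, which this total rules out. ∎

*Proof of Theorem 3.* Consider a code of length $n$ and size $M$ that corrects $t=\lfloor\tau n\rfloor$ errors. Appending arbitrary transmissions preserves this property, because error counts never decrease. We may therefore extend the code to length $b^2$, where $b=\lceil\sqrt n\,\rceil$.

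Put $\eta=b^{-1/2}$, $\lambda_1=0$ and $\mathcal S_1=[M]$. For $j=1,\dots,b$, proceed as follows.

- If $v(\lambda_j)\le\lambda_j\tau_\Gamma$, *play* a block. That is, apply Lemma 2 with $\mathcal S_j$ and $\lambda_j$ to the next $b$ channel uses, obtaining $k_j$ and $\mathcal S_{j+1}$.
- Otherwise, *postpone* the block. Use no channel time, and set $k_j=\tau_\Gamma b$ and $\mathcal S_{j+1}=\mathcal S_j$. This happens only if $\tau_\Gamma<\infty$.

In both cases, put

$$
d_j=\frac{k_j}{b}-\sigma,\qquad\lambda_{j+1}=\max\{0,\lambda_j+\eta d_j\}.
$$

Note that $-\sigma\le d_j\le1$.

*The error budget.* In a played block, Lemma 2 gives $\lambda_jk_j\le b(1+\log q)$. The same bound holds in a postponed block, where $\lambda_jk_j<b\,v(\lambda_j)$.

Hence $d_j<0$ whenever $\lambda_j>\Lambda:=(1+\log q)/\sigma$. One update raises $\lambda_j$ by at most $\eta\le1$, so $\lambda_j\le\Lambda+1$ for all $j$. Summing the inequalities $\eta d_j\le\lambda_{j+1}-\lambda_j$ yields

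$$
\sum_{j=1}^bk_j\le\sigma b^2+(\Lambda+1)b^{3/2}. \tag{12}
$$

*The number of survivors.* For both kinds of block,

$$
\log|\mathcal S_{j+1}|\ge\log|\mathcal S_j|-bV(\lambda_j)+\lambda_jk_j-\log(b+1).
$$

For a played block this is (11). For a postponed block it holds because $bV(\lambda_j)=\lambda_jk_j$. Using $V(\lambda_j)\le F(\sigma)+\lambda_j\sigma$, we obtain

$$
\log|\mathcal S_{j+1}|\ge\log|\mathcal S_j|-bF(\sigma)+b\lambda_jd_j-\log(b+1). \tag{13}
$$

The update rule also gives $\lambda_{j+1}^2\le\lambda_j^2+2\eta\lambda_jd_j+\eta^2d_j^2$. Summing this inequality and using $\lambda_1=0$, we find

$$
\sum_{j=1}^b\lambda_jd_j\ge-\frac\eta2\sum_{j=1}^bd_j^2\ge-\frac{(1+\sigma)^2}{2}\sqrt b .
$$

Therefore (13) implies

$$
\log|\mathcal S_{b+1}|\ge\log M-b^2F(\sigma)-\frac{(1+\sigma)^2}{2}b^{3/2}-b\log(b+1). \tag{14}
$$

*The final contest.* Suppose that $|\mathcal S_{b+1}|\ge3$. The error count of each of its members is the sum of $k_j$ over the played blocks. The number $r$ of unused channel uses is $b$ times the number of postponed blocks.

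If $r>0$, apply Lemma 3 to three members of $\mathcal S_{b+1}$. The quantity $\tau_\Gamma r$ is exactly the sum of $k_j$ over the postponed blocks. Whether or not $r>0$, we obtain a full output sequence on which two messages have at most $\sum_jk_j+1$ errors.

Since $\sigma<\tau$ and $b^2=n+O(\sqrt n)$, inequality (12) shows that this number is at most $t$ for large $n$. That contradicts the assumption on the code.

Hence $|\mathcal S_{b+1}|\le2$, and (14) gives $\log M\le nF(\sigma)+O(n^{3/4})$. ∎

## Appendix F: Proof of Theorem 1

For $\tau=0$, we have $M_\Gamma(n,0)=q^n$ and $F(0)=\log q$.

Let $\tau>0$. Theorem 2, together with the trivial bound $M_\Gamma\ge1$, gives

$$
\liminf_{n\to\infty}\frac1n\log M_\Gamma(n,\lfloor\tau n\rfloor)\ge V(\lambda)-\lambda\tau
$$

for every $\lambda>0$. Since $V$ is continuous at zero, the limit inferior is at least $F(\tau)$.

By Theorem 3, the limit superior is at most $F(\sigma)$ for every $\sigma\in(0,\tau)$. Letting $\sigma\uparrow\tau$ and using the continuity in Proposition 1 completes the proof. ∎
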